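\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\Th}{\Theta}
\newcommand{\vt}{\vartheta}
\newcommand{\al}{\alpha}
\newcommand{\bt}{\beta}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Ex}{\mathbf E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}

\begin{document}

\title{\bf $\Theta$-Function Formulae on an Arbitrary Set of Positive Length}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The recurrence coefficients and the Hankel determinants of the Akhiezer
polynomials are quotients of Riemann $\Th$-functions. When there are
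infinitely many gaps the $\Th$-series may diverge, as it does already for
intervals in geometric progression. We show that the formulae survive on
every compact real set of positive length. The series is the Fourier series
of a measure on the infinite dimensional torus, and we prove that this measure
is quasi-invariant under translation by the frequency vector. Its
Radon-Nikodym derivatives are the $\tau$-functions of reflectionless Jacobi
matrices, on which the shift and the Toda hierarchy act linearly. If harmonic
measure is absolutely continuous, the parametrisation is one-to-one almost
everywhere, which gives a Jacobi inversion theorem without Widom's condition.
On the homogeneous sets of Sodin and Yuditskii the formulae hold at every
point of the torus and describe all reflectionless matrices. There the
quotients of the partial sums of the series converge uniformly, whether or not
the series itself converges.
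\end{abstract}

\section{Introduction}

Polynomials orthogonal on an interval are usually studied by comparison with
those of Chebyshev. On a finite union of intervals the comparison is made with
the polynomials of N.~I.~Akhiezer \cite{Ak}, or more generally with the torus
of finite-gap Jacobi matrices, for which everything can be computed.
Y.~Chen and A.~R.~Its \cite{CI} solved the Riemann-Hilbert problem for the
Akhiezer polynomials, identified their Hankel determinant with a
$\tau$-function, and recovered the formula of \cite{CL},
\begin{equation}\label{CIformula}
D_{n+1}=2^nC^{n(n+1)}\,
\frac{\Th\big((n+\frac12)\tilde L\big)}{\Th\big(\frac12\tilde L\big)},
\end{equation}
where $C$ is the capacity of the set, $\tilde L$ is a vector of harmonic
measures and
\begin{equation}\label{series}
\Th(s)=\sum_{m}\exp\big(i\pi(m,Bm)+2\pi i(m,s)\big).
\end{equation}
The merit of such formulae is that the degree $n$ and the times of the Toda
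flows enter only through a linear motion of the argument of a single function.

We ask what remains of this for a general compact set
\begin{equation}\label{set}
E=[\bt_0,\al_0]\setminus\bigcup_{j\geq1}(\al_j,\bt_j).
\end{equation}
Throughout the paper we assume only that the Lebesgue measure $|E|$ is
positive and that $E$ has no isolated points. The second assumption can always
be met by removing a countable set.

Two approaches to infinitely many gaps have been developed. The first keeps the
$\Th$-function. It starts with the work of H.~P.~McKean and E.~Trubowitz on
Hill's surfaces \cite{MT} and includes \cite{MSS} and \cite{FKT}. It needs
strong quantitative conditions on the surface, under which the series can be
summed or renormalised. The second, due to M.~Sodin and P.~Yuditskii
\cite{SY}, replaces $\Th$-functions by reproducing kernels of character
automorphic Hardy spaces. It gives a bijective Abel map when $E$ is
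{\it homogeneous}, that is, when $|E\cap(x-\delta,x+\delta)|\geq c\delta$ for
$x\in E$ and $0<\delta<1$, and more generally for Widom sets with the Direct
Cauchy Theorem. Szeg\H o asymptotics on homogeneous sets were obtained in
\cite{PY}. A.~Volberg and P.~Yuditskii \cite{VY} treated Widom sets for which
the Direct Cauchy Theorem fails; see also \cite{DLS}. Widom's condition is
retained in all of these works, since it is what makes the Abel sums converge.

In this paper we obtain the $\Th$-formulae for every set (\ref{set}). The
series (\ref{series}) need not converge, but it is always the Fourier series of
a probability measure $\vt$ on the infinite dimensional torus. We read the
quotient $\Th(s+v)/\Th(s)$ as the Radon-Nikodym derivative of a translate of
$\vt$ with respect to $\vt$. Theorem~1 states that these derivatives exist for
the translations which occur in the theory, and that for $\vt$-almost every $s$
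\[
\tau_n(s)=\frac{d\vt(s+nL)}{d\vt(s)},\qquad
a_n^2=C^2\,\frac{\tau_{n+1}\tau_{n-1}}{\tau_n^2},\qquad
D_n=C^{n(n-1)}\,\frac{\tau_n}{\tau_1^{\,n}}
\]
are the $\tau$-function, the recurrence coefficients and the Hankel
determinants of a Jacobi matrix $J(s)$ which is reflectionless on $E$.

Theorem~2 states that $J(s)$ determines $s$, almost everywhere, whenever the
harmonic measure of $E$ is absolutely continuous. This covers all Widom sets.
It also covers all sets which are countable unions of intervals up to a polar
set, with no restriction on the sizes or positions of the intervals. No Abel
sum is used in the proof.

Theorem~3 concerns the Sodin-Yuditskii class. There ``almost every'' becomes
``every'', all reflectionless matrices are obtained, and the derivatives are
uniform limits of quotients of partial sums of (\ref{series}). In particular
(\ref{CIformula}) extends to all homogeneous sets. Outside this class our
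statements hold $\vt$-almost everywhere, and we do not claim to describe every
reflectionless matrix.

That a $\Th$-function is a Gaussian density wrapped round a torus is
classical, and the Cameron-Martin theorem already figures in \cite{MT}. The
same picture explains the appearance of $\Th$ in multi-cut matrix models
\cite{BDE}. The connection between $\Th$-functions and a free field observed
modulo the integers was used by C.~Garban and A.~Sep\'ulveda \cite{GS}. Gaussian
theory takes care of the Toda times. The translation by $L$, which changes the
degree, carries a non-zero total charge and is not covered by the
Cameron-Martin theorem in general. It is here that the length of $E$ enters.

\section{The $\Theta$-Measure}

Let $\Om=\mathbb{CP}^1\setminus E$. We write $\om_z$ for harmonic measure at
$z\in\Om$, $\om=\om_\infty$ for the equilibrium measure, $C$ for the capacity,
and $g(z,w)$ for the Green function, with $g(z)=g(z,\infty)$.

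We shall use some standard potential theory \cite{La,AH}. Let $H$ be the
Hilbert space of real functions on the sphere with square integrable gradient,
modulo constants, with
\[
\langle u,\phi\rangle=\frac1{4\pi}\int\nabla u\cdot\nabla\phi\,dx\,dy .
\]
We always take quasi-continuous representatives. Outside a polar set, the value
of such a function is the limit of its averages over small discs. Let $\eta$
be the difference of two compactly supported probability measures of finite
logarithmic energy. Its potential $U^\eta(z)=-\int\ln|z-t|\,d\eta(t)$ and its
energy $I(\eta)=\int U^\eta d\eta$ satisfy
\begin{equation}\label{pot}
\langle 2U^\eta,\phi\rangle=\int\phi\,d\eta\quad(\phi\in H),\qquad
\|2U^\eta\|^2=2I(\eta).
\end{equation}
Let $H_0(\Om)$ be the closure in $H$ of the smooth functions compactly
supported in $\Om$. It contains every smooth function which vanishes on $E$.

The continuous integer valued functions on $E$, modulo constants, form a free
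Abelian group $\Lambda$. A basis is given by the indicator functions $\chi_j$
of $E\cap[\bt_j,\infty)$, $j\geq1$. Our torus is
\[
\T={\rm Hom}(\Lambda,\R/\Z),\qquad\mbox{with coordinates } s_j=s(\chi_j).
\]
For $\chi\in\Lambda$, take a smooth extension to the sphere and subtract its
projection on $H_0(\Om)$. The resulting function $u_\chi$ equals
$\int\chi\,d\om_z$ at $z\in\Om$, and equals $\chi$ quasi-everywhere on $E$. Put
$u_j=u_{\chi_j}$, let $H_E$ be the closed span of the $u_j$, and define
\begin{equation}\label{periods}
B_{jk}=2\pi i\langle u_j,u_k\rangle,\qquad L_j=u_j(\infty),\qquad
v_j(u)=\langle u,u_j\rangle\quad(u\in H).
\end{equation}
A function $f$ which is smooth on $[\bt_0,\al_0]$ will be identified with any
smooth extension to the sphere. Its projection on $H_E$, and hence $v(f)$,
depends only on its values on $E$. By the Weierstrass theorem in $C^1$, the
projections of the real polynomials are dense in $H_E$.

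A probability measure $\rho$ on $E$ defines a point $[\rho]\in\T$, namely
$\chi\mapsto\int\chi\,d\rho$ mod~$1$. Thus $[\om]=L$. If $\rho$ has finite
energy, then (\ref{pot}) gives
\begin{equation}\label{rho}
[\rho]=L+v(p_\rho),\qquad p_\rho:=2U^{\rho-\om}.
\end{equation}

Let $W(u)$, $u\in H$, be the centred Gaussian process with covariance
$\langle\cdot,\cdot\rangle$, and let $\sigma$ be the random point of $\T$ given by
$\sigma(\chi)=W(u_\chi)$ mod $1$. We call the law $\vt$ of $\sigma$ the
{\it $\Th$-measure} of $E$. For every finitely supported integer vector $m$,
\begin{equation}\label{fourier}
\int_\T e^{-2\pi i(m,s)}d\vt(s)=e^{i\pi(m,Bm)},
\end{equation}
so that (\ref{series}) is the Fourier series of $\vt$.

For $v\in\T$ we denote by $R_v$ the function in $L^1(\vt)$, if there is one,
such that
\[
\int F(s-v)\,d\vt(s)=\int F(s)R_v(s)\,d\vt(s)
\]
for all bounded $F$. If $\vt$ has a positive density $\Th$, then
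$R_v(s)=\Th(s+v)/\Th(s)$. If $R_v$ and $R_w$ exist and are positive, the
definition gives
\begin{equation}\label{cocycle}
R_{v+w}(s)=R_v(s)R_w(s+v).
\end{equation}

\head{Proposition 1.} {\it Put $\cE(u)=\exp(-W(u)-\frac12\langle u,u\rangle)$.
For every $u\in H$ the function $R_{v(u)}$ exists and is positive, and
\begin{equation}\label{CM}
R_{v(u)}(\sigma)=\Ex[\cE(u)\,|\,\sigma],\qquad
\zeta_u(\sigma):=\frac{d}{dt}R_{tv(u)}(\sigma)\Big|_{t=0}
=-\Ex[W(u)\,|\,\sigma].
\end{equation}
The derivative is taken in $L^2$. Both functions depend only on the projection
of $u$ on $H_E$, and they depend continuously on $u$ as elements of $L^2(\vt)$.}

\head{Proof.} By the Cameron-Martin theorem \cite{Ja}, the process
$W(\cdot)-\langle u,\cdot\rangle$ has density $\cE(u)$ with respect to $W$.
This change replaces $\sigma$ by $\sigma-v(u)$, which gives the first formula.
The rest follows because $u\mapsto\cE(u)$ is differentiable from $H$ to $L^2$.
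\hfill$\square$

\medskip
For complex $u$ we extend $W$ linearly and $\langle\cdot,\cdot\rangle$
bilinearly, and take (\ref{CM}) as the definition of $R_{v(u)}$. In finite genus
this is again $\Th(s+v(u))/\Th(s)$, by analytic continuation. We write $V$ and
$\zeta$ for $v(f)$ and $\zeta_f$ when $f(x)=x$.

The same process $W$ serves for all sets at once, which allows us to compare them.

\head{Proposition 2.} {\it Let $E'\subset E$ be two sets of the form
(\ref{set}), and let $\rho$ be a probability measure on $E'$. Primes refer to
$E'$. If $R'_{[\rho]}$ exists, then so does $R_{[\rho]}$, and}
\[
R_{[\rho]}(\sigma)=\Ex\big[R'_{[\rho]}(\sigma')\,|\,\sigma\big].
\]

\head{Proof.} Restriction of functions from $E$ to $E'$ induces a homomorphism
$q:\T'\to\T$, which sends $[\rho]$ to $[\rho]$. For $\chi\in\Lambda$ the
difference $u_\chi-u'_\chi$ lies in $H_0(\Om')$, and so is orthogonal to
$H_{E'}$. Hence $\sigma=q(\sigma')+\nu$ with $\nu$ independent of $\sigma'$, and
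\[
\Ex F(\sigma-[\rho])=\Ex F\big(q(\sigma'-[\rho])+\nu\big)
=\Ex\big[F(\sigma)R'_{[\rho]}(\sigma')\big].
\]
This is the assertion. \hfill$\square$

\section{Reflectionless Jacobi Matrices}

Let $J$ be a bounded two-sided Jacobi matrix,
\[
(J\psi)_n=a_{n+1}\psi_{n+1}+b_n\psi_n+a_n\psi_{n-1},\qquad a_n>0,
\]
and let $SJ$ be the matrix with coefficients $a_{n+1},b_{n+1}$. Let $m_+(z)$ and
$m_-(z)$ be the corner entries of the resolvents of the restrictions of $J$ to
$n\geq1$ and $n\leq-1$. Then $G(z)=\big((J-z)^{-1}\big)_{00}$ satisfies
\begin{equation}\label{green}
-1/G=z-b_0+a_1^2m_++a_0^2m_- .
\end{equation}
The matrix is {\it reflectionless} on $E$ if the boundary values from above satisfy
\begin{equation}\label{refl}
x-b_0+a_1^2m_+(x)+a_0^2\,\overline{m_-(x)}=0\quad\mbox{for almost every }x\in E.
\end{equation}
This property is invariant under $S$. We denote by $\cJ(E)$ the set of matrices
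which are reflectionless on $E$ and have spectrum contained in $E$.

Convergence of Jacobi matrices will always mean convergence of each entry, with
uniformly bounded norms. For a real polynomial $f$, let $T_f^t$ be the Toda flow
\begin{equation}\label{lax}
\dot J=\tfrac12\big[f(J)_{>}-f(J)_{<},\,J\big],
\end{equation}
where $>$ and $<$ denote the strictly upper and lower triangular parts. We use
the following known facts.

\head{J1.} A limit of Jacobi matrices which are reflectionless on a fixed set of
positive measure is reflectionless on that set \cite{R1}.

\head{J2.} The flows $T^t_f$ exist for all $t$, are isospectral, and are
continuous with respect to the above convergence \cite{Te,R2}.

\head{Lemma 1.} {\it Every $J\in\cJ(E)$ satisfies $a_n\geq|E|/(\sqrt2\,\pi)$.
Moreover, if $K\subset[-1,1]$ and $|K|\to2$, then $a_0\to\frac12$ uniformly on
$\cJ(K)$.}

\head{Proof.} By (\ref{green}) and (\ref{refl}), on $E$ we have
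$|G|={\rm Im}\,G$ and $1/|G|=2a_0^2\,{\rm Im}\,m_-$. Both $G$ and $m_-$ are
Stieltjes transforms of probability measures. Therefore
\[
|E|^2\leq\int_E|G|\,dx\int_E\frac{dx}{|G|}\leq\pi\cdot2\pi a_0^2 .
\]
For the second claim it is enough to consider a convergent sequence
$J_k\in\cJ(K_k)$ with $\sum(2-|K_k|)<\infty$. By {\bf J1} the limit is
reflectionless on $\bigcap_{k\geq n}K_k$ for all large $n$, hence on $[-1,1]$.
It therefore belongs to $\cJ([-1,1])$, whose only element has $a_n=\frac12$ and
$b_n=0$. \hfill$\square$

\medskip
In particular $\cJ(E)$ is compact.

We also recall the divisor of $J\in\cJ(E)$; see \cite{SY,VY}. The function $G$
increases on each gap $(\al_k,\bt_k)$. Let $x_k$ be its zero there. If there is
no zero, put $x_k=\al_k$ when $G>0$ and $x_k=\bt_k$ when $G<0$. An interior point
$x_k$ is a pole of exactly one of $m_\pm$, since a common pole would be an
eigenvalue of $J$. Put $\ep_k=1$ if it is a pole of $m_-$, and $\ep_k=-1$
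otherwise. When $E$ is regular for the Dirichlet problem and the sums converge,
we define the Abel map and the Green potential of the divisor by
\begin{align}
\cA(J)_j&=-\frac{L_j}{2}+\frac12\sum_k\ep_k\big(u_j(x_k)-u_j(\bt_k)\big)
\mod 1,\label{abel}\\
Y_J(z)&=\sum_k\ep_k\,g(z,x_k).\label{Y}
\end{align}
Neither depends on the sign $\ep_k$ attached to an end point.

\section{Finitely Many Intervals}

In this section $E$ has finitely many gaps. Let $2A_j$ be the analytic function
with real part $u_j$ which vanishes at $\bt_0$. The $dA_j$ are the normalised
differentials of the first kind on the hyperelliptic curve of $E$, the
$a$-cycles lying over the gaps. The period matrix is the matrix $B$ of
(\ref{periods}), and $\Th$ is the positive density of $\vt$. For
$|z|>r:=\max_E|x|$ put
\[
f_z(x)=\ln(1-x/z),\qquad \Phi(z)=z\exp\int f_z\,d\om .
\]
We take the branch with $A(\infty)=L/2$. Applying (\ref{pot}) to $\om_z-\om$, we
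find that $v(f_z)=L/2-A(z)$.

The next statement is the classical finite-gap theory in our notation; see
\cite{Kr}, \cite[Chapters 8, 9 and 13]{Te} and, for Akhiezer's divisor, \cite{CI}.

\head{Proposition 3.} {\it The formulae
\begin{align}
a_n^2&=C^2\,\frac{\Th(s+(n+1)L)\,\Th(s+(n-1)L)}{\Th(s+nL)^2},\label{fa}\\
b_n&=\int x\,d\om+\partial_V\ln\frac{\Th(s+(n+1)L)}{\Th(s+nL)}\label{fb}
\end{align}
define a bijection $s\mapsto J(s)$ of $\T$ onto $\cJ(E)$, whose inverse is
$\cA$. We have $T_f^tJ(s)=J(s+tv(f))$. The Baker-Akhiezer function
\[
\Psi_n(z)=\Phi(z)^n\,\frac{\Th(s+nL+v(f_z))}{\Th(s+nL)}
\]
satisfies}
\begin{equation}\label{rec}
z\Psi_n=\Psi_{n+1}+b_n\Psi_n+a_n^2\Psi_{n-1},\qquad \Psi_{-1}=-m_-\Psi_0 .
\end{equation}

\head{Remark 4.1} The signs and constants may be checked as follows. A positive
circuit round $E\cap[\bt_k,\infty)$ multiplies $\Phi$ by $e^{2\pi iL_k}$ and adds
the $k$-th column of $B$ to $-A$, so that $\Psi_n/\Psi_0$ is single valued.
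Expanding (\ref{rec}) at the two points over $\infty$ gives (\ref{fa}) and
(\ref{fb}). The exponential factor belonging to (\ref{lax}) is $e^{t(f-F)/2}$,
where $F$ is the multivalued analytic function in $\Om$ with ${\rm Re}\,F=f$ on
$E$. The same circuit multiplies it by $e^{2\pi itv_k(f)}$. Finally, the
$A(\bt_k)$, $k\geq1$, are odd half-periods, so the $\bt_k$ are the zeros of
$\Th(A)$. Riemann's theorem on the zeros of $\Th(s+L/2-A)$ then reads
$\cA(J(s))=s$.

\medskip
We need two consequences. The first is
\begin{equation}\label{blaschke}
\ln\left|\frac{\Th(s+L/2+A(z))}{\Th(s+L/2-A(z))}\right|=Y_{J(s)}(z).
\end{equation}
Indeed, the left side is single valued in $\Om$ because $s$ is real. It vanishes
on $E$, where $A+\bar A$ is an integer vector. By (\ref{rec}) it has the same
logarithmic singularities as the right side. Since
$A(z)=L/2+V/z+O(z^{-2})$, letting $z\to\infty$ along the real axis gives
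\begin{equation}\label{blaschke2}
\ln R_L(s)=Y_{J(s)}(\infty),\qquad
\zeta(s)+\zeta(s+L)=\lim_{z\to\infty}z\big(Y_{J(s)}(z)-Y_{J(s)}(\infty)\big).
\end{equation}

The second consequence is that second derivatives of $\ln\Th$ are local
functions of $J$.

\head{Lemma 2.} {\it Let $f$ be a real polynomial, and put
$Q_f(J)=\sum_{k<0\leq l}f(J)_{kl}^2$. Up to constants independent of $s$,}
\begin{align}
\ln R_{v(f)}(s+L)-\ln R_{v(f)}(s)&=\int_0^1 f\big(T_f^tJ(s)\big)_{00}\,dt,
\label{loc1}\\
\ln R_{v(f)}(s)-\zeta_f(s)&=\int_0^1(1-t)\,Q_f\big(T_f^tJ(s)\big)\,dt .
\label{loc2}
\end{align}

\head{Proof.} Let $\partial$ be the derivative along $v(f)$. By Taylor's formula
it suffices to show that
\[
F_1=\partial\ln\frac{\Th(s+L)}{\Th(s)}-f(J(s))_{00},\qquad
F_2=\partial^2\ln\Th(s)-Q_f(J(s))
\]
are constant. Equation (\ref{lax}) gives
\[
\partial\ln a_1^2=f(J)_{11}-f(J)_{00},\qquad
\partial f(J)_{00}=Q_f(SJ)-Q_f(J).
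\]
With (\ref{fa}), these say that $F_1(s+L)=F_1(s)$ and
$F_2(s+L)-F_2(s)=\partial F_1(s)$. If $1,L_1,L_2,\dots$ are rationally
independent, it follows that first $F_1$, and then $F_2$, is constant. Sets with
this property are dense among those with a given number of gaps, because the map
from the end points to $L$ is a submersion \cite{To}. Since $F_1$ and $F_2$
depend continuously on the end points, they are always constant.
\hfill$\square$

\section{Infinite Genus and the Hankel Determinant}

We return to a general set (\ref{set}). Let $E_N$ be $[\bt_0,\al_0]$ with the
first $N$ gaps removed; an index $N$ marks the objects belonging to $E_N$. Then
$C_N\to C$ and $\om_N\to\om$ weakly, so that $L^N\to L$ in each coordinate. As
$U^{\om_N}=-\ln C_N$ on $E$, we also have
\begin{equation}\label{energy}
I(\om_N-\om)=\ln(C_N/C)\to0 .
\end{equation}

Let $\Pi_N$ be the orthogonal projection on $M_N=H_0(\Om)\ominus H_0(\Om_N)$.
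Since the $\Om_N$ exhaust $\Om$, we have $\Pi_N\to0$ strongly. Extend $\chi_j$ to a
smooth function which is locally constant near $E_j$. Then
$u_j^N=u_j+\Pi_N\chi_j$ for $N\geq j$, and so
\begin{equation}\label{noise}
\sigma^N_j=\sigma_j+W(\Pi_N\chi_j)\longrightarrow\sigma_j
\quad\mbox{in probability.}
\end{equation}
For functions $F_N$ on $\T_N$ and $F$ on $\T$, we write $F_N\leadsto F$ if
$F_N(\sigma^N)\to F(\sigma)$ in probability.

\head{Lemma 3.} {\it {\rm(a)} If $Z$ is a square integrable function of $W$, then
$\Ex[Z|\sigma^N]\to\Ex[Z|\sigma]$ in $L^2$. In particular
$R^N_{v^N(u)}\leadsto R_{v(u)}$ and $\zeta^N_u\leadsto\zeta_u$ for every real or
complex $u$.

{\rm(b)} Let $w^N\in\T_N$ converge to $w\in\T$ in each coordinate. Suppose that
$R^N_{-w^N}$ and $R_{-w}$ exist and have $L^2$ norms at most $c$. Then
$F_N\leadsto F$ implies $F_N(\cdot+w^N)\leadsto F(\cdot+w)$.}

\head{Proof.} (a) Conditional expectations are contractions, so it suffices to
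treat total sets of $Z$. If $Z$ is a trigonometric polynomial in $\sigma$, the
claim follows from (\ref{noise}). It therefore holds for all square integrable
functions of $\sigma$.

Now let $Z=\cE(u)$; these variables are total in $L^2$. Put
$Z_N=\cE(u-\Pi_Nu)$, so that $Z_N\to Z$ in $L^2$. The pair $(Z_N,\sigma)$ is
independent of the restriction of $W$ to $M_N$, and $\sigma^N$ is a function of
$\sigma$ and of this restriction. Hence
\[
\Ex[Z_N|\sigma^N]=\Ex\big[\,\Ex[Z_N|\sigma]\,\big|\,\sigma^N\big].
\]
By the case already treated, the right side tends to $\Ex[Z|\sigma]$.

(b) Given $\delta>0$, choose a trigonometric polynomial $P$ with
$\vt(|F-P|>\delta)<\delta$. By (\ref{noise}), $\vt_N(|F_N-P|>2\delta)<2\delta$ for
large $N$. By the Schwarz inequality, $\sigma+w$ and $\sigma^N+w^N$ fall in these
exceptional sets with probability at most $c\sqrt{2\delta}$ each. It remains to
note that $P(\sigma^N+w^N)\to P(\sigma+w)$ in probability. \hfill$\square$

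\medskip
We can now prove our first main result.

\head{Theorem 1.} {\it Let $E\subset\R$ be a compact set of positive length
without isolated points. Then $\vt$ is equivalent to its translate by $L$, and
$R_L$ and $1/R_L$ belong to $L^2(\vt)$. Put $\tau_n=R_{nL}$. For $\vt$-almost
every $s$, the formulae
\begin{equation}\label{main}
a_n^2=C^2\,\frac{\tau_{n+1}(s)\,\tau_{n-1}(s)}{\tau_n(s)^2},\qquad
b_n=\int x\,d\om+\zeta(s+(n+1)L)-\zeta(s+nL)
\end{equation}
define a matrix $J(s)\in\cJ(E)$, and $J(s+L)=SJ(s)$. Furthermore:

{\rm(i)} If $\mu_s$ is the spectral measure of the restriction of $J(s)$ to
$n\geq0$, then
\begin{equation}\label{hankel}
D_n[\mu_s]:=\det\Big(\int x^{j+k}d\mu_s\Big)_{j,k=0}^{n-1}
=C^{n(n-1)}\,\frac{\tau_n(s)}{\tau_1(s)^n}.
\end{equation}

{\rm(ii)} For every real polynomial $f$ and every real $t$, we have
$T_f^tJ(s)=J(s+tv(f))$ almost everywhere.

{\rm(iii)} For every $z$ with $|z|>r$, the function
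$\Psi_n=\Phi(z)^nR_{v(f_z)}(s+nL)$ satisfies (\ref{rec}) almost everywhere.}

\head{Proof.} {\it Step 1: quasi-invariance.} By (\ref{fa}) and Lemma 1,
\begin{equation}\label{kappa}
R^N_{L^N}R^N_{-L^N}=\frac{a_0^2}{C_N^2}\geq
\kappa:=\frac{8|E|^2}{\pi^2(\al_0-\bt_0)^2}
\end{equation}
everywhere on $\T_N$. Here we used $|E_N|\geq|E|$ and $C_N\leq(\al_0-\bt_0)/4$.
Omitting the index $N$ and using the invariance of Haar measure, we obtain
\[
\int R_L^2\,d\vt=\int\frac{\Th(s+L)^2}{\Th(s)}\,ds
=\int\frac{\Th(s)^2}{\Th(s-L)}\,ds
\leq\frac1\kappa\int\Th(s+L)\,ds=\frac1\kappa .
\]
The same bound holds for $-L$, and it does not depend on the genus. Thus, for
every trigonometric polynomial $P$ and all large $N$,
\[
\Big|\int P(s\mp L^N)\,d\vt_N\Big|^2\leq\frac1\kappa\int|P|^2d\vt_N .
\]
By (\ref{noise}) the inequality persists for $\vt$ and $L$. By the Riesz theorem,
$R_L$ and $R_{-L}$ exist and have $L^2$ norms at most $\kappa^{-1/2}$. Since both
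translates of $\vt$ are absolutely continuous with respect to $\vt$, they are
equivalent to it. All the $\tau_n$ exist by (\ref{cocycle}).

{\it Step 2: convergence of the quotients.} Apply Proposition 2 to
$E\subset E_N$ and $\rho=\om$. This gives
$R^N_{[\om]}(\sigma^N)=\Ex[R_L(\sigma)|\sigma^N]$, so that
$R^N_{[\om]}\leadsto R_L$ by Lemma 3(a). On $\T_N$ we have
\[
L^N=[\om]+w^N,\qquad w^N=v^N\big(2U^{\om_N-\om}\big).
\]
By (\ref{pot}) and (\ref{energy}), $2U^{\om_N-\om}\to0$ in $H$. Hence $w^N\to0$ in
each coordinate, and $R^N_{\pm w^N}(\sigma^N)\to1$ in $L^2$ by (\ref{CM}). Now
(\ref{cocycle}) and Lemma 3(b) give
\[
R^N_{L^N}=R^N_{w^N}\cdot R^N_{[\om]}(\cdot+w^N)\leadsto R_L .
\]
Lemma 3(b) applies to the translations $\pm L^N$, by Step 1, and to $tv^N(f)$, by
(\ref{CM}). Using it repeatedly, we find that
\[
\tau^N_n\leadsto\tau_n,\quad \zeta^N(\cdot+nL^N)\leadsto\zeta(\cdot+nL),\quad
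R^N_{v^N(u)}(\cdot+nL^N)\leadsto R_{v(u)}(\cdot+nL).
\]
In particular (\ref{kappa}) holds in the limit, and so
$1/R_L\leq R_{-L}/\kappa$ belongs to $L^2$.

{\it Step 3: the matrix.} Comparing (\ref{fa}) and (\ref{fb}) with (\ref{main}),
we see that $J_N\leadsto J$ in each entry. Along a subsequence,
$J_N(\sigma^N)\to J(\sigma)$ almost surely. The limit is reflectionless on $E$ by
{\bf J1}. The operators converge strongly, so its spectrum lies in
$\bigcap E_N=E$. The relation $J(s+L)=SJ(s)$ follows from (\ref{cocycle}).

The squared norm of the $k$-th monic orthogonal polynomial of $\mu_s$ is
\[
h_k=a_1^2\cdots a_k^2=C^{2k}\,\frac{\tau_{k+1}}{\tau_k\,\tau_1},
\]
and $D_n=h_0\cdots h_{n-1}$ gives (\ref{hankel}). For (ii), pass to the limit in
$T_f^tJ_N(s)=J_N(s+tv^N(f))$, using {\bf J2} on the left and Lemma 3(b) on the
right. For (iii), pass to the limit in (\ref{rec}), noting that $m_-(z)$ is a
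continuous function of $J$ for $|z|>r$. \hfill$\square$

\head{Remark 5.1} By Steps 2 and 3 and {\bf J2}, both sides of (\ref{loc1}) and
(\ref{loc2}) converge in the sense $\leadsto$. A limit in probability of
constants is constant. Hence Lemma 2 holds $\vt$-almost everywhere for every set
(\ref{set}).

\section{The Jacobi Inversion Problem}

We next ask whether $J(s)$ determines $s$. The Abel sum (\ref{abel}) is not
available in general, and we argue differently. By Remark 5.1 the matrix
determines the second derivatives of $\ln\Th$, so what is missing is the
gradient. We shall show that a unit charge placed close to a density point of
$E$ hardly moves the $\Th$-measure. This fixes the gradient.

Let $x$ be a Lebesgue density point of $E$. For small $y>0$, let $E'$ be the
closure of $E\setminus[x-y,x+y]$, and let $\rho_{x,y}$ be the harmonic measure of
$\mathbb{CP}^1\setminus E'$ at the point $x$. It is a probability measure on $E$
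of finite energy. By (\ref{rho}) and Theorem 1, $R_{[\rho_{x,y}]}$ exists and is
positive.

\head{Lemma 4.} {\it {\rm(a)} $\ln R_{[\rho_{x,y}]}\to0$ in $L^2(\vt)$ as $y\to0$.

{\rm(b)} For each $\phi\in H$ we have $\int\phi\,d\rho_{x,y}\to\phi(x)$ at all
density points $x$ outside a polar set.}

\head{Proof.} The map $t\mapsto y/(t-x)$ sends $x$ to $\infty$, $E'$ to a set
$K\subset[-1,1]$, and $\rho=\rho_{x,y}$ to the equilibrium measure $\om_K$. Since
$x$ is a density point,
\[
|K|=\int_{E'}\frac{y\,dt}{(t-x)^2}\to2 .
\]

(a) Let $a$ be the minimum of $a_0$ on $\cJ(K)$. By Lemma 1, $a\to\frac12$. Since
${\rm cap}\,K\leq\frac12$, Theorem 1 for the set $K$ gives $R_LR_{-L}\geq4a^2$ on
the torus of $K$. As $R_{-L}$ has mean one, the mean of $1/R_L$ is at most
$1/(4a^2)$.

The Dirichlet integral is conformally invariant. Our map therefore identifies
the tori and the $\Th$-measures of $E'$ and $K$, and it takes $[\rho]$ to the
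frequency vector of $K$. So $1/R'_{[\rho]}$ has mean at most $1/(4a^2)$. By
Proposition 2 and Jensen's inequality, the same is true of $1/R_{[\rho]}$. From
$(\ln t)^2\leq t+t^{-1}-2$ we conclude that
\[
\int\big(\ln R_{[\rho]}\big)^2d\vt\leq\frac1{4a^2}-1\to0 .
\]

(b) Let $\lambda$ be normalised area measure on the disc $|z-x|<y/2$. By the mean
value property, $\rho$ is the balayage of $\lambda$ on $E'$. Hence
$I(\rho-\lambda)$ is the Green energy of $\lambda$ in the complement of $E'$. The
function $g_{E'}(z,w)+\ln|z-w|$ is harmonic in each variable on the disc, and
equals $\ln(y/{\rm cap}\,K)$ at $z=w=x$. Therefore
\[
I(\rho-\lambda)=\frac14+\ln\frac{2}{{\rm cap}\,K},
\]
which stays bounded, as ${\rm cap}\,K\geq|K|/4$.

The measures $\om_K$ also have bounded energies. Thus
$\om_K([-\delta,\delta])\to0$ as $\delta\to0$, uniformly in small $y$. This is
the mass which $\rho$ gives to $|t-x|\geq y/\delta$, so $\rho$ converges weakly to
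the unit mass at $x$. Consequently $\int\phi\,d(\rho-\lambda)\to0$ for smooth
$\phi$. By (\ref{pot}) and the bound on $I(\rho-\lambda)$, this extends to all
$\phi\in H$. Finally, $\int\phi\,d\lambda\to\phi(x)$ outside a polar set.
\hfill$\square$

\head{Theorem 2.} {\it Suppose, in addition to the assumptions of Theorem 1, that
$\om$ is absolutely continuous with respect to Lebesgue measure. Then
$s\mapsto J(s)$ is one-to-one on a set of full $\vt$-measure. It is thus an
isomorphism of measure spaces onto its image, which turns the shift and all the
Toda flows into translations of $\T$.}

\head{Proof.} Let $\cF$ be the $\sigma$-algebra on $\T$ generated by $J(s)$ and
the $\vt$-null sets. We must show that $\cF$ contains all Borel sets.

By Remark 5.1, the functions $\ln R_{v(u)}-\zeta_u$ and
$\ln R_{v(u)}(\cdot+L)-\ln R_{v(u)}$ are $\cF$-measurable when $u$ is a
polynomial. By Proposition 1 and quasi-invariance they depend continuously on
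$u$, in measure, and they depend only on the projection of $u$ on $H_E$. So they
are $\cF$-measurable for every $u\in H$. Adding them and using (\ref{cocycle}), we
find that
\begin{equation}\label{meas}
\ln R_{v(u)}-\zeta_u\quad\mbox{and}\quad \ln R_{L+v(u)}-\ln R_L-\zeta_u
\quad\mbox{are $\cF$-measurable.}
\end{equation}

For $\delta>0$, let $\cK_\delta$ be the set of $u\in H$ such that
$\ln R_L+\zeta_u$ lies within distance $\delta$, in $L^2(\vt)$, of the subspace of
$\cF$-measurable functions. Here $\ln R_L\in L^2$ by Theorem 1. Since
$u\mapsto\zeta_u$ is linear and bounded, $\cK_\delta$ is closed and convex. By
(\ref{rho}), (\ref{meas}) and Lemma 4(a), for each density point $x$,
\begin{equation}\label{inK}
p_{\rho_{x,y}}\in\cK_\delta\quad\mbox{for all sufficiently small }y .
\end{equation}

We claim that $p_\rho\in\cK_\delta$ for every absolutely continuous probability
measure $\rho$ on $E$ of finite energy. If not, the Hahn-Banach theorem provides
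$\phi\in H$ and $c>0$ with $\langle u-p_\rho,\phi\rangle\geq c$ for all
$u\in\cK_\delta$. By (\ref{inK}) and (\ref{pot}),
\[
\int\phi\,d\rho_{x,y}\geq\int\phi\,d\rho+c
\]
for small $y$. Lemma 4(b) then gives $\phi(x)\geq\int\phi\,d\rho+c$ for Lebesgue
almost every $x\in E$, hence for $\rho$-almost every $x$. Integrating with
respect to $\rho$, we reach a contradiction.

As $\delta$ is arbitrary, $\ln R_L+\zeta_{p_\rho}$ is $\cF$-measurable for all such
$\rho$. By Harnack's inequality each $\om_z$ has a bounded density with respect
to $\om$, so we may take $\rho=\om_z$. The choice $z=\infty$ gives $p_\rho=0$ and
shows that $\ln R_L$ is $\cF$-measurable. Hence $\zeta_u$ is $\cF$-measurable for
$u=p_{\om_z}$, $z\in\Om$.

For $\phi\in H_E$ we have $\langle p_{\om_z},\phi\rangle=\phi(z)-\phi(\infty)$. The
projections of the $p_{\om_z}$ are therefore total in $H_E$, and every $\zeta_u$ is
$\cF$-measurable. By (\ref{meas}), so is every $R_{v(u)}$. But
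$R_{v(u)}(\sigma)=\Ex[\cE(u)|\sigma]$, and the $\cE(u)$ are total in $L^2$. Thus
the $R_{v(u)}$ are total in $L^2(\vt)$, and every function in $L^2(\vt)$ is
$\cF$-measurable. In particular each coordinate $s_j$ agrees almost everywhere
with a Borel function of $J(s)$. \hfill$\square$

\head{Remark 6.1} On an interval contained in $E$, the measure $\om$ is dominated
by the equilibrium measure of that interval. Theorem 2 therefore applies whenever
$E$ is the union of countably many intervals and a polar set. Such a set need not
even be regular for the Dirichlet problem.

\section{Widom Sets}

A set $E$ is a {\it Widom set} if it is regular and
\begin{equation}\label{widom}
\sum_k\ \max_{[\al_k,\bt_k]}g<\infty .
\end{equation}
Its harmonic measure is then absolutely continuous. We use the following theorem
of Sodin and Yuditskii (\cite{SY}; see also \cite{VY}): {\it if $E$ is a Widom set
for which the Direct Cauchy Theorem holds, and in particular if $E$ is
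homogeneous, then the Abel map $\cA$ is injective on $\cJ(E)$.} Our map
(\ref{abel}) differs from theirs only by signs and a translation. Injectivity is
the only consequence of the Direct Cauchy Theorem that we need.

\head{Lemma 5.} {\it Let $E$ be a Widom set, and let $J_N\in\cJ(E_N)$ converge to
$J$. Then $\cA_N(J_N)\to\cA(J)$ in each coordinate, and $Y^N_{J_N}\to Y_J$ uniformly
near $\infty$. Similarly, $\cA(J)$ and $Y_J$ depend continuously on $J\in\cJ(E)$.}

\head{Proof.} The functions $G$ of the matrices $J_N$ converge locally uniformly
on each gap, so $x_k(J_N)\to x_k(J)$. Suppose that $x_k(J)$ is interior, and is an
eigenvalue of, say, the left half of $J$. By strong convergence the left half of
$J_N$ has an eigenvalue nearby, and by (\ref{green}) this must be $x_k(J_N)$. So
the signs $\ep_k$ eventually agree.

By regularity, $u_j^N\to u_j$ and $g_N(z,\cdot)\to g(z,\cdot)$ uniformly on
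$[\bt_0,\al_0]$, for $|z|>r$. Hence the sums (\ref{abel}) and (\ref{Y}) converge
term by term, the first modulo $1$. It remains to find summable majorants.

Fix a circle which avoids $E_j$, passes through the $j$-th gap, and separates the
two parts of $E_j$. On it, $g_N\geq g_j\geq1/c_j>0$ for $N\geq j$. The maximum
principle gives $u_j^N\leq c_jg_N$ on one side of the circle, and
$1-u_j^N\leq c_jg_N$ on the other. Thus
\[
|u_j^N(x)-u_j^N(\bt_k)|\leq c_j\,g(x),\qquad x\in[\al_k,\bt_k],\quad k\neq j .
\]
By Harnack's inequality, $g_N(z,x)\leq g(z,x)\leq c\,g(x)$ for $|z|\geq2r$. In view
of (\ref{widom}), dominated convergence applies to both sums. The functions
$Y^N_{J_N}$ are harmonic and uniformly bounded on $|z|>2r$, so they converge
uniformly near $\infty$. The same argument with $E_N$ replaced by $E$ proves
continuity. \hfill$\square$

\medskip
Let $\Th_{[N]}$ be the partial sum of (\ref{series}) over $m\in\Z^N$, formed with
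the period matrix of $E$ itself. For regular $E$ the $u_j$ are linearly
independent in $H$. By (\ref{fourier}), $\Th_{[N]}$ is then the density of
$(s_1,\dots,s_N)$ under $\vt$. It is smooth and positive, so $\vt$ has full
support.

\head{Theorem 3.} {\it Let $E$ be a Widom set. Then $\cA(J(s))=s$, and
(\ref{blaschke2}) holds, for $\vt$-almost every $s$.

Suppose moreover that $E$ is homogeneous, or more generally that $\cA$ is
injective. Then $\tau_n$ and $\zeta$ have continuous versions on $\T$, with
$\tau_n>0$, and
\begin{equation}\label{uniform}
\tau_n(s)=\lim_{N\to\infty}\frac{\Th_{[N]}(s+nL)}{\Th_{[N]}(s)},\qquad
\zeta(s)=\lim_{N\to\infty}\partial_V\ln\Th_{[N]}(s),
\end{equation}
uniformly on $\T$. With these versions, (\ref{main}) is a homeomorphism of $\T$
onto the whole of $\cJ(E)$, and statements {\rm(i)} and {\rm(ii)} of Theorem 1 hold
for every $s$.}

\head{Proof.} Along a subsequence, almost surely, $\sigma^N\to\sigma$ and
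$J_N(\sigma^N)\to J(\sigma)$, and the left sides of (\ref{blaschke2}) converge. The
first assertion now follows from Proposition 3 and Lemma 5.

The image of the compact set $\cJ(E)$ under the continuous map $\cA$ is closed and
has full measure, so it is all of $\T$. If $\cA$ is injective, it is therefore a
homeomorphism, and $\cA^{-1}$ is a continuous version of $J(s)$. By
(\ref{blaschke2}) and Lemma 5, $\ln R_L$ and $\zeta(s)+\zeta(s+L)$ have continuous
versions. So does $\zeta(s+L)-\zeta(s)=b_0-\int x\,d\om$. Hence $\zeta$ has a
continuous version and, by (\ref{cocycle}), so does each $\ln\tau_n$. The identities
in question hold almost everywhere and have continuous sides, so they hold
everywhere.

By the definition of $R_v$, the quotient $\Th_{[N]}(s+v)/\Th_{[N]}(s)$ is the
conditional expectation of $R_v$ given $s_1,\dots,s_N$. Differentiating along $V$
shows that $\partial_V\ln\Th_{[N]}$ is the conditional expectation of $\zeta$. The
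conditional expectation of a continuous function differs from that function by at
most its largest oscillation on the sets where $s_1,\dots,s_N$ are fixed. This
bound holds almost everywhere, hence everywhere in our case by continuity. It
tends to zero by uniform continuity, which proves (\ref{uniform}).
\hfill$\square$

\head{Remark 7.1} The measure cannot in general be replaced by a function.
Consider the homogeneous set
\[
E=\{0\}\cup\bigcup_{k\geq0}\big[\tfrac12\,4^{-k},\,4^{-k}\big].
\]
Let $\phi$ be smooth, supported in $\frac14<|z|<2$ and equal to $1$ near
$[\frac12,1]$. The indicator $\chi$ of the $k$-th interval has the extension
$\phi(4^kz)$, so $\|u_\chi\|\leq\|\phi\|$ for all $k$. Infinitely many terms of
(\ref{series}) thus have modulus at least $e^{-2\pi^2\|\phi\|^2}$. By the
Riemann-Lebesgue lemma, $\vt$ is not absolutely continuous with respect to Haar
measure. Nor is there any positive continuous function $F$ with
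$F(s+v)/F(s)=R_v(s)$ for all $v\in v(H)$. Otherwise $\vt/F$ would be invariant
under the dense subgroup $v(H)$, and so would be a multiple of Haar measure.

\section{The Formulae for Homogeneous Sets}

We close by writing out the result for a homogeneous set $E$, which may be a
Cantor set. Let $J$ be any matrix in $\cJ(E)$ and put $s=\cA(J)$. By Theorems 1
and 3,
\begin{align*}
a_n^2&=C^2\lim_{N\to\infty}
\frac{\Th_{[N]}(s+(n+1)L)\,\Th_{[N]}(s+(n-1)L)}{\Th_{[N]}(s+nL)^2},\\
b_n&=\int x\,d\om+\lim_{N\to\infty}\partial_V\ln
\frac{\Th_{[N]}(s+(n+1)L)}{\Th_{[N]}(s+nL)},\\
D_n&=C^{n(n-1)}\lim_{N\to\infty}
\frac{\Th_{[N]}(s+nL)\,\Th_{[N]}(s)^{n-1}}{\Th_{[N]}(s+L)^n}.
\end{align*}
Replacing $s$ by $s+tV$ gives the solution, with initial value $J$, of the Toda
lattice
\[
\dot a_n=\tfrac12a_n(b_n-b_{n-1}),\qquad \dot b_n=a_{n+1}^2-a_n^2 .
\]
The first two limits are uniform in $n$ and $t$.

The Akhiezer polynomials of $E$ are orthogonal with respect to the measure $\mu$
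defined by
\[
\int\frac{d\mu(x)}{z-x}=\frac1{\sqrt{(z-\bt_0)(z-\al_0)}}
\prod_{j\geq1}\sqrt{\frac{z-\al_j}{z-\bt_j}} .
\]
The right side is $-G(z)$ for the matrix $J^*\in\cJ(E)$ with $x_j=\al_j$ for all
$j$ \cite{SY,VY}. Put $\tilde L_j=1-L_j$. By (\ref{abel}) and (\ref{blaschke2}),
$\cA(J^*)=\frac12\tilde L$ and $\tau_1(\frac12\tilde L)=1$.

The reflection $n\mapsto-n$ preserves this divisor, and so it preserves $J^*$.
Restricting $J^*$ to even sequences, we see that the off-diagonal recurrence
coefficients of $\mu$ are $\sqrt2\,a_1,a_2,a_3,\dots$. Hence
$h_n=2C^{2n}\tau_{n+1}/\tau_n$ for $n\geq1$. Since $\Th_{[N]}$ is even and
$L=-\tilde L$ on $\T$, we arrive at
\[
D_{n+1}[\mu]=2^nC^{n(n+1)}\lim_{N\to\infty}
\frac{\Th_{[N]}\big((n+\frac12)\tilde L\big)}{\Th_{[N]}\big(\frac12\tilde L\big)} .
\]
This is formula (\ref{CIformula}) for an arbitrary homogeneous set.

\begin{thebibliography}{99}

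\bibitem{AH} D. R. Adams and L. I. Hedberg, {\it Function Spaces and Potential
Theory}, Springer, 1996.

\bibitem{Ak} N. I. Akhiezer, Orthogonal polynomials on several intervals,
{\it Soviet Math. Dokl.} {\bf 1} (1960), 989--992.

\bibitem{BDE} G. Bonnet, F. David and B. Eynard, Breakdown of universality in
multi-cut matrix models, {\it J. Phys. A} {\bf 33} (2000), 6739--6768.

\bibitem{CI} Y. Chen and A. R. Its, A Riemann-Hilbert approach to the Akhiezer
polynomials, {\it Phil. Trans. R. Soc. A} {\bf 366} (2008), 973--1003.

\bibitem{CL} Y. Chen and N. Lawrence, A generalization of the Chebyshev
polynomials, {\it J. Phys. A} {\bf 35} (2002), 4651--4699.

\bibitem{DLS} D. Damanik, L. Li and N. Strungaru, Almost periodicity properties
arising from the Sodin-Yuditskii theory, arXiv:2610.36403.

\bibitem{FKT} J. Feldman, H. Kn\"orrer and E. Trubowitz, {\it Riemann Surfaces of
Infinite Genus}, CRM Monograph Series 20, Amer. Math. Soc., 2003.

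\bibitem{GS} C. Garban and A. Sep\'ulveda, Statistical reconstruction of the
Gaussian free field and KT transition, arXiv:2002.12284.

\bibitem{Ja} S. Janson, {\it Gaussian Hilbert Spaces}, Cambridge University Press,
1997.

\bibitem{Kr} I. M. Krichever, Algebraic curves and non-linear difference
equations, {\it Russian Math. Surveys} {\bf 33}:4 (1978), 255--256.

\bibitem{La} N. S. Landkof, {\it Foundations of Modern Potential Theory},
Springer, 1972.

\bibitem{MT} H. P. McKean and E. Trubowitz, Hill's surfaces and their theta
functions, {\it Bull. Amer. Math. Soc.} {\bf 84} (1978), 1042--1085.

\bibitem{MSS} W. M\"uller, M. Schmidt and R. Schrader, Hyperelliptic Riemann
surfaces of infinite genus and solutions of the KdV equation, {\it Duke Math. J.}
{\bf 91} (1998), 315--352.

\bibitem{PY} F. Peherstorfer and P. Yuditskii, Asymptotic behavior of polynomials
orthonormal on a homogeneous set, {\it J. Anal. Math.} {\bf 89} (2003), 113--154.

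\bibitem{R1} C. Remling, The absolutely continuous spectrum of Jacobi matrices,
{\it Ann. of Math.} {\bf 174} (2011), 125--171.

\bibitem{R2} C. Remling, Generalized reflection coefficients, {\it Comm. Math.
Phys.} {\bf 337} (2015), 1011--1026.

\bibitem{SY} M. Sodin and P. Yuditskii, Almost periodic Jacobi matrices with
homogeneous spectrum, infinite dimensional Jacobi inversion, and Hardy spaces of
character-automorphic functions, {\it J. Geom. Anal.} {\bf 7} (1997), 387--435.

\bibitem{Te} G. Teschl, {\it Jacobi Operators and Completely Integrable Nonlinear
Lattices}, Amer. Math. Soc., 2000.

\bibitem{To} V. Totik, Polynomial inverse images and polynomial inequalities,
{\it Acta Math.} {\bf 187} (2001), 139--160.

\bibitem{VY} A. Volberg and P. Yuditskii, Kotani-Last problem and Hardy spaces on
surfaces of Widom type, {\it Invent. Math.} {\bf 197} (2014), 683--740.

\end{thebibliography}

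\end{document}
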